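\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\LL}{\mathsf L}
\newcommand{\PPPP}{\mathfrak P}
\newcommand{\VV}{\mathcal V}
\newcommand{\JJ}{\mathcal J}
\newcommand{\aA}{\mathcal A}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\p}{\partial}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

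\begin{document}
\title{Exponential mixing for a viscous fluid stirred by a randomly forced rigid body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rigid body of arbitrary shape translates in a viscous incompressible fluid that fills the rest of the plane and is subject to Ekman friction. A constant force and a white noise act on the body, and no random force acts on the fluid. We prove that the coupled system has a unique stationary measure and is exponentially mixing, for all positive values of the viscosity, the friction, and the noise intensity. For an analytic body moving along a line, one Brownian motion is enough, provided that the body has no axis of symmetry parallel to that line. The noise directly excites only potential flows, from which the Euler nonlinearity creates no vorticity. We show that the linearised system is nevertheless approximately controllable, owing to nonlinear interactions in the boundary layer.

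\smallskip\noindent
{\bf AMS subject classifications:} 35Q30, 37A25, 60H15, 74F10, 93B05.

\smallskip\noindent
{\bf Keywords:} fluid--rigid body system, exponential mixing, degenerate noise, controllability, boundary layer, steady streaming.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Does shaking a single solid determine the long-time statistics of the whole fluid around it? We study this question in two dimensions. Let $\Sigma\subset\R^2$ be the compact set bounded by a smooth Jordan curve $\Gamma$, let $D=\R^2\setminus\Sigma$, and let $n$ be the unit normal pointing into $D$. The body $\Sigma$ has mass $m>0$ and translates, without rotating, with a velocity $\ell(t)$ in a subspace $\LL\subset\R^2$. In coordinates attached to the body, the equations of motion are
\begin{gather}
\p_tu-\nu\Delta u+\gamma u+(u-\ell)\cdot\nabla u+\nabla p=0,\quad \diver u=0\quad\text{in }D,\qquad u|_\Gamma=\ell,\label{0.1}\\
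m\dot\ell=\Pi_\LL\int_\Gamma\bigl(\nu(\nabla u+\nabla u^{\top})-pI\bigr)n\dd s+F+\sigma\dot\beta_0 .\label{0.2}
\end{gather}
Here $\nu>0$ is the viscosity, $\gamma>0$ is the Ekman friction, $\Pi_\LL$ is the orthogonal projection onto $\LL$, $F\in\LL$, $\sigma>0$, and $\beta_0$ is a standard Brownian motion in $\LL$. We make one assumption.
\begin{description}
\item[Geometry.] {\sl Either {\rm(a)} $\LL=\R^2$, or {\rm(b)} $\LL$ is a line, $\Gamma$ is real-analytic, and $\Sigma$ has no axis of symmetry parallel to $\LL$.}
\end{description}
Extending $u$ by $\ell$ inside $\Sigma$, we obtain a Markov family $(u_t,\IP_u)$ in the space $H$ of flows of finite energy, defined in~\eqref{H}. Let $\PPPP_t$ and $\PPPP_t^*$ be its semigroups.

\begin{mt}
Under the geometric assumption, for any $\nu,\gamma,m,\sigma>0$ and $F\in\LL$, system \eqref{0.1},~\eqref{0.2} has exactly one stationary measure $\mu$ on $H$. This measure has a finite second moment, and there are $C,c>0$ such that
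\begin{equation}\label{mix}
\Bigl|\PPPP_tf(u)-\int_Hf\dd\mu\Bigr|\le C\Lip(f)\,(1+\|u\|)\,e^{-ct}
\end{equation}
for all $t\ge0$, $u\in H$, and Lipschitz functions $f:H\to\R$. In particular, the body has a mean velocity $\bar\ell\in\LL$ that does not depend on the initial flow:
\begin{equation}\label{lln}
\E_u\Bigl|\frac1t\int_0^t\ell(t')\dd t'-\bar\ell\,\Bigr|^2\le \frac{C(1+\|u\|^2)}{t}.
\end{equation}
\end{mt}

The force $F$ may be large and $\nu,\gamma,\sigma$ may be small. Thus the theorem covers the wake of a towed body at any Reynolds number, with an arbitrarily weak noise in the towing force. In case~(a), no genericity of the shape is required.

The theory of stochastic fluid--structure interaction has so far dealt mainly with well-posedness; see~\cite{BHR} and the references there. We know of no earlier proof of unique ergodicity for a Navier--Stokes fluid coupled to a rigid body. For the fluid alone, the subject goes back to \cite{FM,KS0,EMS,BKL}; see the book~\cite{KS}. On the torus, Hairer and Mattingly~\cite{HM,HM2} proved exponential mixing for a noise whose dimension is independent of the viscosity, and bounded noises of this kind are treated in~\cite{KNS}. For bounded domains, mixing under interior or boundary noise with many components is proved in~\cite{S1,S2}, and a localised degenerate noise is the subject of the recent preprint~\cite{loc}. In unbounded domains, the known rates are exponential for a bounded non-degenerate force~\cite{N} and polynomial for white noise~\cite{NZ,Z}. In our setting the domain is unbounded, the noise is white and of dimension one or two, and the rate is exponential.

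The main difficulty is to see how the noise spreads. On the torus, the Euler nonlinearity generates new Fourier modes from the forced ones \cite{AS,MP,HM}. Here an impulse given to the body produces a potential flow, and by Kelvin's theorem the Euler nonlinearity makes no vorticity out of such flows. Randomness can enter the vorticity only through the boundary layer.

We prove that the linearised system is almost surely approximately controllable by the force on the body (Theorem~\ref{T:dense}). Suppose that a solution of the adjoint system vanishes on the body. We test it against Stokes layers of thickness $\delta$, along a sequence $\delta\to0$ on which the rescaled Brownian path converges to a harmonic oscillation. The limit is an identity on $\Gamma$ whose coefficients $3-3i$ and $3-5i$ are those of the classical theory of steady streaming~\cite{Ray,LH}. They are linearly independent over $\R$, and this replaces the bracket condition. An iteration shows that the adjoint vorticity vanishes on $\Gamma$. The next order of the expansion gives the same for its normal derivative on an arc, and the unique continuation theorem of Fabre and Lebeau~\cite{FL,F} applies.

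Mixing is deduced from controllability in Section~\ref{S:1}. The hypotheses of that criterion are checked in Section~\ref{S:2}, except for the one just described, which occupies Section~\ref{S:3}.

We add two comments on the assumptions. If $\LL$ is a line and $\Sigma$ has an axis of symmetry parallel to it, then the symmetric flows form an invariant subspace, and Theorem~\ref{T:dense} fails on it. So, for analytic bodies, condition~(b) is necessary and sufficient for that theorem. We do not treat rotating bodies or the case $\gamma=0$.

\subsection*{Notation}

Replacing $u$ by $\nu^{-1}u(t/\nu,x)$, we assume from now on that $\nu=1$. We set
\begin{equation}\label{H}
H=\{u\in L^2(\R^2,\R^2):\ \diver u=0,\ u=\ell_u\text{ on $\Sigma$ for some }\ell_u\in\LL\},
\end{equation}
$V=H\cap H^1(\R^2,\R^2)$, and $V_0=\{u\in V:\ell_u=0\}$. The scalar products in $H$ and $V$ are
$$
\lag u,v\rag=\int_Du\cdot v\dd x+m\,\ell_u\cdot\ell_v,\qquad \lag u,v\rag_1=\int_D(\nabla u:\nabla v+\gamma\, u\cdot v)\dd x,
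$$
and the norms are $\|\cdot\|$ and $\|\cdot\|_1$. By the trace inequality, $\|u\|_1^2\ge\lambda\|u\|^2$ for some $\lambda>0$. We write $\XX_T=C([0,T],H)\cap L^2(0,T;V)$. Lebesgue and Sobolev spaces are taken over $D$ unless another domain is shown.

\smallskip\noindent
We use $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\p_2,\p_1)$, $\curl u=\p_1u_2-\p_2u_1$, and $\{f,g\}=\nabla^\perp f\cdot\nabla g$.

\smallskip\noindent
In a thin collar $\OO=\{0<y<y_0\}$ we use the distance $y$ to $\Gamma$ and the arclength $s$, increasing in the direction $n^\perp$. Then $\mathrm dx=\mathfrak j\dd s\dd y$, where $\mathfrak j=1$ on $\Gamma$, and $\{f,g\}=\mathfrak j^{-1}(\p_yf\,\p_sg-\p_sf\,\p_yg)$. A prime on a function on $\Gamma$ means $\p_s$. The cut-off $\chi\in C_0^\infty([0,y_0))$ equals $1$ near $0$.

\smallskip\noindent
$C(X)$ and $C^a(X)$ denote continuous and locally H\"older $X$-valued functions on the open interval $(0,T)$. An exponent $a-$ means that the statement holds for every exponent less than $a$. The sign $\lesssim$ means an inequality up to a constant factor.

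\section{Abstract criterion}\label{S:1}

In this section $H$ is any separable Hilbert space. Let $\beta$ be a finite-dimensional Brownian motion with constant drift and invertible covariance, and let $\mathcal E_T$ be its Cameron--Martin space on $[0,T]$. We consider a Markov family $u_t=S_t(u,\beta)$ in $H$, where $S_t$ is Borel and depends only on $\beta|_{[0,t]}$. We assume that there are positive constants $\lambda,\eta_0,C,C_0$ and functionals $I_T(u,\beta)\ge0$ such that the following holds for every $T>0$.

\medskip
{\bf (i) Dissipation.} {\sl For any $u\in H$, we have $\E\|u_T\|^2\le e^{-\lambda T}\|u\|^2+C$ and}
$$
\E\, e^{\eta_0\|u_T\|^2}\le C\exp(\eta_0e^{-\lambda T}\|u\|^2),\qquad \E\, e^{\eta_0I_T}\le C\exp(\eta_0\|u\|^2+CT).
$$

{\bf (ii) Regularity.} {\sl Almost surely, the map $(u,\zeta)\mapsto S_T(u,\beta+\zeta)$ is of class $C^1$ on $H\times\mathcal E_T$, and}
$$
\|S_T(u',\beta+\zeta)-S_T(u,\beta)\|\le G_T\,(\|u'-u\|+\|\zeta\|_{\mathcal E_T}),\qquad G_T:=Ce^{C_0I_T(u,\beta)}.
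$$
We denote its partial derivatives at $(u,0)$ by $\JJ:H\to H$ and $\aA:\mathcal E_T\to H$.

\medskip
{\bf (iii) Asymptotic compactness.} {\sl Almost surely, $u^n\rightharpoonup u$ and $\xi^n\rightharpoonup0$ imply}
\begin{align*}
\limsup\|S_T(u^n,\beta)-S_T(u,\beta)\|&\le e^{-\lambda T}\limsup\|u^n-u\|,\\
\limsup\|\JJ\xi^n\|&\le e^{-\lambda T}\limsup\|\xi^n\|.
\end{align*}

{\bf (iv) Accessibility of the origin.} {\sl For any $R,r>0$ and all sufficiently large integers $n$, we have $\inf_{\|u\|\le R}\IP_u\{\|u_n\|\le r\}>0$.}

\medskip
{\bf (v) Controllability of the linearisation.} {\sl For any $u\in H$, the image of $\aA$ is almost surely dense in $H$.}

\begin{theorem}\label{T:abs}
If {\rm(i)--(v)} hold, then there is a unique stationary measure $\mu$. It has a finite second moment and satisfies~\eqref{mix}.
\end{theorem}

The principle that a control with dense image can compensate a linearisation of the form ``contraction plus compact'' is due to Nersesyan~\cite{N}, following~\cite{S2,KNS}; see also~\cite{CXZ}. Versions for Gaussian noise are developed in~\cite{LLL,LLS}, and the finite-valued choice of a compensator in Step~2 appears in~\cite{LLS}. For the use of small powers of the distance, see~\cite{BKS}. The weight constructed in Step~1 lets us work without a Lyapunov function with compact level sets.

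\begin{proof}
{\it Step 1: A weight.} Let $\mathsf P_k$ be finite-rank orthogonal projections increasing to $I$, with $\mathsf P_0=0$, and let $\mathsf Q_k=I-\mathsf P_k$. For any $k\ge0$ and $\theta>0$ there is $k'>k$ such that
\begin{equation}\label{tail}
\bigl(\E_u\|\mathsf Q_{k'}u_1\|^2\bigr)^{1/2}\le e^{-\lambda}\|\mathsf Q_ku\|+\theta(1+\|u\|^2),\quad u\in H.
\end{equation}
Indeed, suppose that $u^n$ violates this inequality with $k'=n$. By~(i), the sequence $u^n$ is bounded, so we may assume that $u^n\rightharpoonup u$ and $\|\mathsf Q_ku^n\|\to r$. Then $\limsup\|u^n-u\|\le r$, and (iii) gives $\limsup\|\mathsf Q_nS_1(u^n,\beta)\|\le e^{-\lambda}r$ almost surely. The uniform integrability provided by~(i) yields a contradiction.

Let $k_0=0$, and let $k_j$ be given by~\eqref{tail} with $k=k_{j-1}$ and $\theta=e^{-\lambda j}$. The functions $N_J(u)=\sum_{j=1}^Je^{\lambda j/2}\|\mathsf Q_{k_j}u\|$ satisfy
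\begin{equation}\label{NJ}
\bigl(\E_uN_J(u_1)^2\bigr)^{1/2}\le e^{-\lambda/2}N_J(u)+C(1+\|u\|^2),
\end{equation}
with $C$ independent of $J$. Put $\VV_J(u)=e^{\eta\|u\|^2}(1+N_J(u))$, $c_0=(1-e^{-\lambda})/2$, and $\alpha=c_0\eta/C_0$. If $8\eta\le\eta_0$, then (i) and the inequalities of H\"older and Jensen give
$$
\bigl(\E_uG_1^{2\alpha}e^{2\eta\|u_1\|^2}\bigr)^{1/2}\le\exp\bigl(C'\eta+(1-c_0)\eta\|u\|^2\bigr),
$$
with $C'$ independent of $\eta$. Fix $\eta$ so small that, in addition, $C'\eta\le\lambda/4$ and $\alpha\le1/8$. Then
$$
\frac{\E_uG_1^\alpha\VV_J(u_1)}{\VV_J(u)}\le e^{-\lambda/4}+\frac{C(1+\|u\|^2)e^{-c_0\eta\|u\|^2}}{1+N_J(u)}.
$$
The right-hand side is bounded. Moreover, with $q=e^{-\lambda/8}$, there is $M$ independent of $J$ such that
\begin{equation}\label{out}
\E_uG_1^\alpha\VV_J(u_1)\le q\VV_J(u)\quad\text{for }u\notin X_J:=\{\|u\|+N_J(u)\le M\}.
\end{equation}
By (i) and iteration of~\eqref{NJ}, there is $C_2$ such that $(\E_u\VV_J(u_T)^{4/3})^{3/4}\le C_2$ for all integers $J,T\ge1$ and all $u\in X_J$. We define
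$$
[f]_J=\sup_{u\ne u'}\frac{|f(u)-f(u')|}{\VV_J(u)\|u-u'\|^\alpha}.
$$

\smallskip
{\it Step 2: Contraction on $X_J$.} Fix an integer $T$ with $C_2(2e^{-\lambda T})^\alpha\le q/2$. We claim that there are $J$ and $C_1$ such that
\begin{equation}\label{in}
|\PPPP_Tf(u)-\PPPP_Tf(u')|\le\bigl(q[f]_J+C_1\osc f\bigr)\|u-u'\|^\alpha
\end{equation}
for all $u\in X_J$, $u'\in H$, and bounded continuous $f$. Suppose that this fails for $J=C_1=n$ at some $u^n$, $u^n+\xi^n$, $f_n$. Then $\|\xi^n\|^\alpha<1/n$. Since $u^n\in X_n$, the sequence $u^n$ is precompact, and we may assume that $u^n\to u$ strongly.

Consider $\JJ$ and $\aA$ at this point $u$. By~(iii), almost surely $\|\JJ\mathsf Q_k\|<\frac32e^{-\lambda T}$ for some $k$. By~(v), there is then a finite-rank operator $R:H\to\mathcal E_T$ such that
\begin{equation}\label{comp}
\|\JJ+\aA R\|<2e^{-\lambda T}.
\end{equation}
Fix an orthonormal basis of $\mathcal E_T$; the corresponding coordinates of $\beta$ are independent Gaussian variables. We can choose $R=R(\beta)$ measurably from a countable family of operators, each taking values in the span of finitely many basis vectors. Let $\theta>0$. First replace $R$ by $0$ on an event of probability at most $\theta/2$, so that it takes finitely many values. Then approximate its level sets in probability by finite unions of boxes in finitely many coordinates. We obtain a map $R(\beta)$ that is constant on the cells of a finite partition into boxes and satisfies $\E(1+\|R\|)\mathbf 1_{\mathcal N}\le\theta$, where $\mathcal N$ is the event that \eqref{comp} fails. A Gaussian density restricted to a box has bounded variation. Hence the laws of $\beta+R(\beta)\xi$ and $\beta$ differ by at most $C_\theta\|\xi\|$ in total variation.

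Set
$$
q_n=\|\xi^n\|^{-1}\|S_T(u^n+\xi^n,\beta+R\xi^n)-S_T(u^n,\beta)\|.
$$
By~(ii), $q_n\le(1+\|R\|)G_T(u^n,\beta)$, and $\limsup q_n\le2e^{-\lambda T}$ outside $\mathcal N$. By~(i), $\E G_T(u^n,\beta)^{8\alpha}$ is bounded in $n$. Therefore
$$
\limsup(\E q_n^{4\alpha})^{1/4}\le(2e^{-\lambda T})^\alpha+C_T\theta^{1/8}.
$$
On the other hand,
$$
|\PPPP_Tf_n(u^n)-\PPPP_Tf_n(u^n+\xi^n)|\le C_2(\E q_n^{4\alpha})^{1/4}[f_n]_n\|\xi^n\|^\alpha+C_\theta\|\xi^n\|\osc f_n.
$$
For small $\theta$ and large $n$, this contradicts the choice of $f_n$.

\smallskip
{\it Step 3: Mixing.} Fix $J$ as in~\eqref{in} and put $a_n=[\PPPP_nf]_J$. By~(ii) and Step~1, $a_n\le Ca_{n-1}$. For $n\ge T$, we use \eqref{out} outside $X_J$ and \eqref{in} on $X_J$ to get
$$
a_n\le\max\{qa_{n-1},\ qa_{n-T}+C_1\osc f\}.
$$
Thus $a_n\le Cq^{n/T}a_0+C_1(1-q)^{-1}\osc f$. Let $N=1+4C_1/(1-q)$ and
$$
d(u,u')=\min\Bigl\{1,\ N\sup_{[f]_J\le1}|f(u)-f(u')|\Bigr\}.
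$$
This is a continuous metric, and $d(u,u')\ge\min\{1,\|u-u'\|\}$. If $f$ is $1$-Lipschitz for $d$, then $\osc f\le1$ and $[f]_J\le N$, so that $a_n\le N/2$ for large $n$. Denote by $\mathcal W_d$ the optimal transport cost associated with $d$. By Kantorovich duality, for all large $n$,
\begin{equation}\label{contr}
\mathcal W_d(\PPPP_n^*\delta_u,\PPPP_n^*\delta_{u'})\le\tfrac12d(u,u')\quad\text{if }d(u,u')<1.
\end{equation}
By (iv), applied to two independent trajectories, for any $R$ and all large $n$,
\begin{equation}\label{small}
\sup_{\|u\|,\|u'\|\le R}\mathcal W_d(\PPPP_n^*\delta_u,\PPPP_n^*\delta_{u'})<1.
\end{equation}
We now use the weak Harris theorem \cite[Theorem~4.8]{HMS}. It states that \eqref{contr}, \eqref{small}, and the first inequality in~(i) imply that, for some $t_1>0$, the map $\PPPP_{t_1}^*$ contracts $\mathcal W_{\tilde d}$ by the factor $1/2$, where $\tilde d(u,u')^2=d(u,u')(1+\|u\|^2+\|u'\|^2)$. Since $\|u-u'\|\lesssim\tilde d(u,u')$, we obtain, for the usual Kantorovich distance $\mathcal W$ and any measure $\mu'$ with a finite second moment,
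$$
\mathcal W(\PPPP_t^*\delta_u,\PPPP_t^*\mu')\le Ce^{-ct}\Bigl(1+\|u\|^2+\int\|v\|^2\mu'(\mathrm dv)\Bigr)^{1/2}.
$$
Taking $u=0$ and $\mu'=\PPPP_{t'}^*\delta_0$, we see that $\PPPP_t^*\delta_0$ converges to a measure $\mu$ with a finite second moment. It is stationary, because (ii) implies the Feller property. Taking $\mu'=\mu$ gives~\eqref{mix}, and uniqueness follows.
\end{proof}

\section{Proof of the Main Theorem}\label{S:2}

We write \eqref{0.1}, \eqref{0.2} as an evolution equation in $H$ and verify Conditions (i)--(v).

\subsection{Preliminaries}

The functional setting is the usual one for fluid--body systems; cf.~\cite{TT}. Let $A$ be the self-adjoint operator in $H$ defined by the form $\lag\cdot,\cdot\rag_1$. Elliptic regularity for the Stokes system and interpolation give $D(A^\theta)\subset H^{2\theta}$ for $0\le\theta\le1$. Define
$$
\lag B(u,v),z\rag=b(u,v,z)=\int_D\bigl((u-\ell_u)\cdot\nabla v\bigr)\cdot z\dd x.
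$$
For $u,v,z\in V$ we have
\begin{equation}\label{b}
b(u,v,z)=-b(u,z,v),\qquad|b(u,v,z)|\lesssim\bigl(\|u\|\|u\|_1\|z\|\|z\|_1\bigr)^{1/2}\|v\|_1 .
\end{equation}

We shall need test fields that slip along $\Gamma$. Let $z\in H\cap H^1(D)$, and let $\vartheta_z$ be the stream function of $z-\ell_z$ in $\OO$ that vanishes on $\Gamma$. The fields $z_\delta=z-\nabla^\perp(\chi(y/\delta)\vartheta_z)$ belong to $V$, and $\|z-z_\delta\|+\delta\|z_\delta\|_1\lesssim\delta^{1/2}\|z\|_{H^1}$. Hence
\begin{equation}\label{frac}
H\cap H^1(D)\subset D(A^{1/4-}).
\end{equation}
On $V$ we have $\int\nabla\varphi:\nabla z=\int\curl\varphi\curl z$. Letting $\delta\to0$ in $\lag\varphi,z_\delta\rag_1$, we get, for $\varphi\in D(A)$,
\begin{equation}\label{green}
\lag A\varphi,z\rag=\int_D(\curl\varphi\curl z+\gamma\varphi\cdot z)\dd x+\int_\Gamma\curl\varphi\ (z-\ell_z)\cdot n^\perp\dd s.
\end{equation}

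For $e\in\LL$, let $K_e\in H$ be the Kirchhoff field. It equals $e$ on $\Sigma$, and in $D$ it is the gradient of a harmonic function vanishing at infinity. For $v\in H$, the field $v-K_{\ell_v}$ is orthogonal to all the $K_e$. Therefore $\lag K_e,v\rag=\mathsf Me\cdot\ell_v$, where $\mathsf M$ is a positive operator on $\LL$. The field $W_e=K_e-e$ is tangent to $\Gamma$, and we call
$$
U_e=W_e\cdot n^\perp\in C^\infty(\Gamma)
$$
the {\it slip velocity}. With $\beta(t)=\mathsf M^{-1}(Ft+\sigma\beta_0(t))$, the weak form of \eqref{0.1},~\eqref{0.2} is
\begin{equation}\label{eq}
\mathrm du+\bigl(Au+B(u,u)\bigr)\dd t=\mathrm dK_{\beta(t)}.
\end{equation}
Let $\mathsf d$ be a smooth positive function in $D$, equal to $y$ near $\Gamma$ and constant near infinity. The next result is proved in the Appendix.

\begin{proposition}\label{P:reg}
The following holds almost surely. For any $T>0$ and any initial condition in $H$, Eq.~\eqref{eq} has a unique solution $u\in\XX_T$, and so does the equation with $\beta+\zeta$, $\zeta\in\mathcal E_T$, in place of $\beta$. The solution of~\eqref{eq} satisfies
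\begin{gather}
u\in C^{1/2-}(H)\cap C^{1/4-}(V\cap L^\infty)\cap C(H^{3/2-}),\qquad u-K_\beta\in C^{3/4-}(H),\label{ureg}\\
\mathsf d\nabla u\in C^{1/2-}(L^2)\cap C(H^1).\label{wreg}
\end{gather}
\end{proposition}

\subsection{Dissipation and regularity}

Put $I_T=\int_0^T\|u\|_1^2\dd t$. By the It\^o formula,
$$
\mathrm d\|u\|^2+\tfrac32\|u\|_1^2\dd t\le C\dd t+\mathrm d\mathcal M,
$$
where $\mathcal M$ is a martingale with $\mathrm d\lag\mathcal M\rag\le C\|u\|^2\dd t$. This gives the first bound in~(i). The other two follow, for small $\eta_0$, from the It\^o formula for $\exp(\eta_0e^{-\lambda(T-t)}\|u_t\|^2)$ and $\exp(\eta_0\|u_t\|^2+\eta_0I_t)$.

By~\eqref{b}, $B$ is a bounded bilinear map from $\XX_T\times\XX_T$ to $L^2(0,T;V')$. The implicit function theorem therefore shows that $S_T(u,\beta+\zeta)$ is smooth in $(u,\zeta)$. Its derivative is $\JJ\xi(0)+\aA\zeta=\xi(T)$, where
\begin{equation}\label{lin}
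\dot\xi+A\xi+B(v,\xi)+B(\xi,u)=K_{\dot\zeta}
\end{equation}
with $v=u$. The difference of two solutions satisfies the same equation with $v=u+\xi$. In both cases, $\frac{\mathrm d}{\mathrm dt}\|\xi\|^2\lesssim\|u\|_1^2\|\xi\|^2+|\dot\zeta|^2$, and (ii) follows.

\subsection{Asymptotic compactness}

We use the energy method, as in \cite{Rosa,N}. Let $\xi^n$ solve~\eqref{lin} with $\zeta=0$ and $\xi^n(0)\rightharpoonup0$, where $v=u$ or $v=u+\xi^n$. The sequence $\xi^n$ is bounded in $\XX_T\cap H^1(0,T;V')$, and $V$ is compactly embedded into $L^2_{\rm loc}(\R^2)$. So $\xi^n$ is precompact in $L^2(0,T;L^2_{\rm loc}(\R^2))$. Any limit point solves the same equation with zero initial condition, and thus vanishes. In particular, $\ell_{\xi^n}\to0$ in $L^2(0,T)$.

The sequence $\xi^n$ is also bounded in $L^4((0,T)\times D)$. Approximating $\nabla u$ in $L^2((0,T)\times D)$ by bounded functions with compact support, we see that $\int_0^T|b(\xi^n,u,\xi^n)|\dd t\to0$. Both parts of~(iii) now follow from
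$$
\tfrac{\mathrm d}{\mathrm dt}\|\xi^n\|^2+2\lambda\|\xi^n\|^2\le2|b(\xi^n,u,\xi^n)|.
$$

\subsection{Approximate controllability}

Let $Y(t)=\int_0^te^{-(t-t')A}\dd K_{\beta(t')}$. The law of $\beta$ on $[0,n]$ is equivalent to that of a centred Brownian motion, for which $Y$ is a centred Gaussian vector in $C([0,n],V)$; see the Appendix. Hence the event $\sup_{[0,n]}\|Y\|_1\le\varepsilon$ has positive probability for every $\varepsilon>0$. On this event, for small $\varepsilon$, the function $r=u-Y$ satisfies $\frac{\mathrm d}{\mathrm dt}\|r\|^2+\lambda\|r\|^2\le C\varepsilon^4$. This proves~(iv).

Condition (v) is contained in the next theorem, which is proved in Section~\ref{S:3}.

\begin{theorem}\label{T:dense}
Under the geometric assumption, almost surely the image of $\aA$ is dense in $H$ for every $T>0$ and every initial condition.
\end{theorem}

Theorem~\ref{T:abs} now gives the existence and uniqueness of $\mu$ and inequality~\eqref{mix}. Put $\bar\ell=\int\ell_u\,\mu(\mathrm du)$. By~\eqref{mix}, (i), and the Markov property,
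$$
\bigl|\E_u(\ell(t)-\bar\ell)\cdot(\ell(t')-\bar\ell)\bigr|\lesssim(1+\|u\|^2)e^{-c|t-t'|}.
$$
Integrating in $t$ and $t'$, we get~\eqref{lln}. This proves the Main Theorem.

\section{Controllability of the linearisation}\label{S:3}

Here we prove Theorem~\ref{T:dense}. Apart from Proposition~\ref{P:reg} and Lemma~\ref{L:BM}, the argument is deterministic. Constants may depend on the path, the solutions, and the test functions, but not on the small parameter $\delta$.

\subsection{The adjoint system}

Let $\varphi_T\in H$ be orthogonal to the image of $\aA$, and let $\varphi\in\XX_T$ solve
\begin{equation}\label{adj}
\dot\varphi=A\varphi+B^*(u)\varphi,\qquad\varphi(T)=\varphi_T,
\end{equation}
where $\lag B^*(u)\varphi,z\rag=b(u,z,\varphi)+b(z,u,\varphi)$. By the antisymmetry of $b$,
\begin{equation}\label{Bstar}
\|B^*(v)\varphi\|\lesssim\|v\|_{L^p}\|\nabla\varphi\|_{L^q}+\|v\|\|\varphi\|_1,\qquad\tfrac1p+\tfrac1q=\tfrac12 .
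\end{equation}
Since $0=\lag\aA\zeta,\varphi_T\rag=\int_0^T\mathsf M\dot\zeta\cdot\ell_\varphi\dd t$ for all $\zeta$, we have $\ell_\varphi\equiv0$. We must show that $\varphi\equiv0$. Write
$$
\ell=\ell_u,\quad w=u-\ell=\nabla^\perp\vartheta,\quad\Omega=\curl u,\qquad\varphi=\nabla^\perp\psi,\quad\omega=\Delta\psi,
$$
where $\vartheta$ and $\psi$ vanish on $\Gamma$ together with their gradients. In $D$ we have
\begin{gather}
-\p_t\varphi-\Delta\varphi+\gamma\varphi-w\cdot\nabla\varphi+\textstyle\sum_j\varphi_j\nabla w_j+\nabla\pi=0,\label{adjpde}\\
-\p_t\omega-\Delta\omega+\gamma\omega=w\cdot\nabla\omega+Q(\nabla w,\nabla\varphi),\label{adjvort}
\end{gather}
where $Q$ is a bilinear form with constant coefficients. The next lemma is proved in the Appendix.

\begin{lemma}\label{L:adj}
We have $\varphi\in C^{3/2-}(H)\cap C^{1-}(V)\cap C^{1/2-}(D(A))\cap C(H^{3-})$. If $\omega=0$ on $(0,T)\times\Gamma$, then also $\omega\in C^{3/2-}(L^2)\cap C(H^{3-})$.
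\end{lemma}

We combine \eqref{green} and \eqref{adj} with the polarised form of the identity $w\cdot\nabla w=\frac12\nabla|w|^2+w^\perp\curl w$. This gives, for $z\in H\cap H^1(D)$,
\begin{multline}\label{weak}
\lag\dot\varphi,z\rag=\int_D(\omega\curl z+\gamma\varphi\cdot z)\dd x+\int_\Gamma\omega\,(z-\ell_z)\cdot n^\perp\dd s\\
+\int_D\bigl(w\curl z+\Omega\,(z-\ell_z)\bigr)\cdot\nabla\psi\dd x.
\end{multline}
For a real function $g\in C^\infty(\Gamma)$ and a real field $P$ on $\overline D$ that is bounded with all its derivatives, we put
$$
Z_g(t)=\int_\Gamma\omega g\dd s,\qquad N_P(t)=\int_D\Omega\,P\cdot\nabla\psi\dd x.
$$
The choice $z=K_e$ in~\eqref{weak} yields
\begin{equation}\label{base}
Z_{U_e}+N_{W_e}\equiv0,\qquad e\in\LL.
\end{equation}

\subsection{Rescaling in time}

Extend $\beta$ to a two-sided Brownian motion with drift. For functions of $\tau\in\R$, we call $\sup_\tau|f(\tau)|/(1+|\tau|)$ the {\it weighted norm}.

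\begin{lemma}\label{L:BM}
Almost surely, for any rational $t_0>0$ and any $e\in\LL$, there is a sequence $\delta\to0$ along which $\delta^{-1}(\beta(t_0+\delta^2\tau)-\beta(t_0))\to(2\cos\tau-2)e$ in the weighted norm.
\end{lemma}
\begin{proof}
The drift contributes $O(\delta)$. The centred Wiener measure has full support in the separable Banach space of continuous functions with $f(0)=0$ and $f(\tau)=o(|\tau|)$ at infinity. It is invariant and ergodic under $f\mapsto2f(\cdot/4)$. So almost every orbit visits each open set infinitely often.
\end{proof}

We fix a rational $t_0\in(0,T)$, a vector $e\in\LL$, and such a sequence. All limits below are taken along it, and $t=t_0+\delta^2\tau$. Let $\varrho\in C_0^\infty(0,T)$ equal $1$ near $t_0$. Let $\mathsf k$ be a Schwartz function whose Fourier transform is supported in $[1/2,2]$ and equals $1$ on $[3/4,5/4]$. For a function $f$ on $(0,T)$ with values in a Banach space, set
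$$
f^\delta(\tau)=\int\mathsf k(\tau-\tau')\,(\varrho f)(t_0+\delta^2\tau')\dd\tau'.
$$
All linear operations are extended to complex-valued functions by linearity. Since all moments of $\mathsf k$ vanish,
\begin{equation}\label{hold}
f\in C^a\quad\Longrightarrow\quad\sup_\tau\|f^\delta(\tau)\|\lesssim\delta^{2a}.
\end{equation}
Similarly, $\|f(t)-f(t_0)\|\lesssim|t-t_0|^a$ implies $\|f^\delta(\tau)\|\lesssim\delta^{2a}(1+|\tau|)^a$. By~\eqref{ureg} and Lemma~\ref{L:BM},
\begin{equation}\label{ell}
\sup|\ell^\delta|\lesssim\delta^{1-},\qquad\sup\|u^\delta-K_{\ell^\delta}\|\lesssim\delta^{3/2-},\qquad\delta^{-1}\ell^\delta\to e^{i\tau}e,
\end{equation}
where the limit holds in the weighted norm.

Let $\TT$ be the space of Schwartz functions $a$ such that $\int e^{i\xi\tau}a(\tau)\dd\tau=0$ for $\xi\notin[3/4,5/4]$. For $a\in\TT$ we write
$$
\hat a=\int e^{i\tau}a(\tau)\dd\tau,\qquad\pair{f,a}=\int(\varrho f)(t_0+\delta^2\tau)\,a(\tau)\dd\tau=\int f^\delta a\dd\tau.
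$$
Let $\kappa=\sqrt{\p_\tau}$ be the Fourier multiplier with symbol $\sqrt{i\xi}$, where the root has positive real part. We apply it only to functions with spectrum in $\{1/2\le|\xi|\le2\}$, which we call {\it band-limited}. On them, $\kappa^je^{-\kappa Y}$, for $j\in\mathbb Z$ and $Y\ge0$, is the convolution with a kernel whose Schwartz seminorms are $O(e^{-cY})$. With $\kappa_0=e^{i\pi/4}$, we have
\begin{equation}\label{kappa}
\kappa e^{i\tau}=\kappa_0e^{i\tau},\qquad\widehat{\kappa a}=\kappa_0^{-1}\hat a,
\end{equation}
and likewise for functions of $\kappa$.

\subsection{Stokes layers}

For $g\in C^\infty(\Gamma)$, let $H_g$ be the bounded harmonic extension of $g$ to $D$. The field $P_g=\nabla^\perp H_g$ is $O(|x|^{-2})$ and is the gradient of a single-valued harmonic function. Set $\tilde g=\chi(y)\,\mathfrak j^{-1/2}g(s)$ and $\Lambda g=\p_y(H_g-\tilde g)|_\Gamma$. For a bounded band-limited function $a$, define
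$$
E[g,a]=\delta\,\tilde g\,e^{-\kappa y/\delta}\kappa^{-1}a,\qquad\Xi[g,a]=\delta H_g\,\kappa^{-1}a-E[g,a].
$$
Then
\begin{equation}\label{slip}
\Xi=0,\qquad\p_y\Xi=ga+\delta(\Lambda g)\kappa^{-1}a\qquad\text{on }\Gamma.
\end{equation}
Recall that $\p_t=\delta^{-2}\p_\tau$. The factor $\mathfrak j^{-1/2}$ makes $2\p_y\tilde g+\tilde g\Delta y$ vanish near $\Gamma$. Hence $\rho=(\p_t-\Delta)E$ satisfies
\begin{equation}\label{res}
|\rho|+\delta|\nabla\rho|\lesssim\delta\,e^{-cy/\delta}\sup|a|.
\end{equation}
If $a\in\TT$, all such bounds come with an additional factor that decays rapidly in $\tau$.

The first lemma identifies the high-frequency part of the vorticity of $u$.

\begin{lemma}\label{L:layer}
Let $\Omega_0=\delta^{-1}\kappa e^{-\kappa y/\delta}\,\tilde U_{\ell^\delta}$. Then, uniformly in $\tau$,
$$
\|\Omega^\delta-\Omega_0\|_{L^2}+\delta^{-1}\|\Omega^\delta-\Omega_0\|_{H^{-1}}\lesssim\delta^{3/2-},\qquad\|\p_y^2\vartheta^\delta-\Omega_0\|_{L^2(\OO)}\lesssim\delta^{1-}.
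$$
\end{lemma}
\begin{proof}
Write $\ell^\delta=\sum_ja_je_j$ in a basis of $\LL$, let $U_j=U_{e_j}$, and set
$$
r=u^\delta-K_{\ell^\delta}+\sum_j\nabla^\perp\Bigl(\Xi[U_j,a_j]-\delta\,\Xi[\Lambda U_j,\kappa^{-1}a_j]+\delta^2y\,\widetilde{\Lambda^2U_j}\,\kappa^{-2}a_j\Bigr).
$$
By~\eqref{slip}, $r$ vanishes on $\Gamma$, so $r(\tau)\in V_0$. Test~\eqref{eq} against $V_0$. The noise and the harmonic gradients $K_e$ and $P_g$ drop out, and we obtain
$$
\delta^{-2}\p_\tau r+A_0r=f,
$$
where $A_0\ge0$ is the Dirichlet Stokes operator in $D$. The function $f$ is the Leray projection of a sum of three kinds of terms, whose $L^2$ norms are bounded as follows.
\begin{itemize}
\item The filtered source $\dot\varrho u-\varrho(\gamma u+w\cdot\nabla u)$ is $O(\delta^{1/2-})$, by \eqref{ureg} and \eqref{hold}.
\item The residuals $\nabla^\perp\rho$ are $O(\delta^{3/2-})$, by \eqref{res} and \eqref{ell}.
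\item The last term in the definition of $r$ contributes $O(\delta^{1-})$.
\end{itemize}
The function $r$ is band-limited. The symbols $(i\xi+\delta^2A_0)^{-1}$ and $\delta A_0^{1/2}(i\xi+\delta^2A_0)^{-1}$ are bounded, with their derivatives in $\xi$, for $|\xi|\ge1/4$, uniformly in $\delta$. Hence $\|r\|+\delta\|\nabla r\|_{L^2}\lesssim\delta^{5/2-}$.

Taking the curl in the definition of $r$, we find
$$
\Omega^\delta-\Omega_0=\curl r+O(\delta^{1-}e^{-cy/\delta})+O(\delta^{3-}),
$$
where the last two terms are supported in $\OO$. This gives the $L^2$ bound. The $H^{-1}$ bound follows with Hardy's inequality, since $\|ye^{-cy/\delta}\|_{L^2(\OO)}\lesssim\delta^{3/2}$. Finally, $\p_y^2\vartheta=n^\perp\cdot\p_yu$ is computed in the same way; the harmonic gradients now contribute $O(\delta^{1-})$.
\end{proof}

We insert $z=\nabla^\perp\Xi[g,a]$, $a\in\TT$, into~\eqref{weak}, multiply by $\varrho$, and integrate in $\tau$. With $E=E[g,a]$, we have $\ell_z=0$, $\curl z=-\Delta E$, and $\lag\varphi,z\rag=\int\omega E\dd x$. Also $\int\Delta E\,\{\vartheta,\psi\}=-\int\vartheta\,\{\Delta E,\psi\}$. After an integration by parts in time, we arrive at the basic identity
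\begin{equation}\label{main}
\pair{Z_g,a}+\delta\pair{Z_{\Lambda g}+N_{P_g},\kappa^{-1}a}+\mathcal L[g,a]=\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal L[g,a]&=\iint\varrho\,\bigl(\vartheta\{\Delta E,\psi\}-\Omega\{E,\psi\}\bigr)\dd x\dd\tau,\\
\mathcal R&=-\iint\omega^\delta(\rho+\gamma E)\dd x\dd\tau+O(\delta^\infty).
\end{align*}
By~\eqref{res}, $|\mathcal R|\lesssim\delta^{3/2}\sup\|\omega^\delta\|_{L^2}+O(\delta^\infty)$. Lemma~\ref{L:adj} and \eqref{hold} give
\begin{equation}\label{R}
\mathcal R=O(\delta^{7/2-}),\qquad\text{and}\quad\mathcal R=O(\delta^{9/2-})\ \text{ if $\omega=0$ on $(0,T)\times\Gamma$}.
\end{equation}
The next two subsections treat $N_P$ and $\mathcal L$.

\subsection{The outer terms}

We shall need only the phase of these terms. Put $\Theta=P\cdot\nabla\psi(t_0)\in H^1_0\cap H^{3-}$ and $N_P^0(t)=\int_D\Omega(t)\Theta\dd x$. We say that a function $f$ is {\it of imaginary type} if there is $c\in\R$ such that $\delta^{-3}\pair{f,a}\to ic\,\hat a$ for all $a\in\TT$.

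\begin{lemma}\label{L:outer}
The function $N_P-N_P^0$ is of imaginary type. If $\nabla\Theta=0$ on $\Gamma$, then so is $N_P$.
\end{lemma}
\begin{proof}
{\it Step 1: A sufficient condition.} Suppose that $f\in C^1$ and that there is a real linear form $c$ on $\LL$ such that
\begin{equation}\label{good}
(\dot f)^\delta=c(\ell^\delta)+o(\delta)\quad\text{in the weighted norm.}
\end{equation}
We have $\pair{f,a}=-\delta^2\pair{\dot f,\p_\tau^{-1}a}+O(\delta^\infty)$. So \eqref{ell} gives $\delta^{-3}\pair{f,a}\to-ic(e)\hat a$, and $f$ is of imaginary type. By~\eqref{ell}, the following contributions to $\dot f$ have the form required in~\eqref{good}: a constant, a bounded real linear functional of $u\in H$, and a term $O(|t-t_0|^{a})$ with $1/2<a\le1$.

\smallskip
{\it Step 2: The first assertion.} Let a star denote the value at $t_0$. Then
$$
N_P-N_P^0=\int_D(\Omega-\Omega_*)\,P\cdot\nabla(\psi-\psi_*)\dd x+\lag v,\varphi-\varphi_*\rag,
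$$
where $v$ is the Leray projection in $D$ of $\Omega_*P^\perp$, extended by zero. In the first term, write $\Omega=\curl(u-K_\beta)$ and integrate by parts. By \eqref{ureg} and Lemma~\ref{L:adj}, it is $O(|t-t_0|^{7/4-})$. Its contribution to the pairing is thus $O(\delta^{7/2-})$.

The derivative of the second term is $\lag v,A\varphi\rag+\lag v,B^*(u)\varphi\rag$. The Leray projection is bounded in $L^2$ and in $H^1$, and $\Omega_*\in H^{1/2-}$. So \eqref{frac} and interpolation give $v\in D(A^{1/10})$. Since $\varphi\in C^{3/5-}(D(A^{9/10}))$, we have $\lag v,A\varphi\rag\in C^{3/5-}$. Furthermore,
$$
B^*(u)\varphi=B^*(u)\varphi_*+B^*(u)(\varphi-\varphi_*).
$$
By~\eqref{Bstar}, the first summand is a bounded linear function of $u\in H$, because $\nabla\varphi_*\in L^\infty$. The second is $O(|t-t_0|^{1-})$ in $H$. Thus \eqref{good} holds.

\smallskip
{\it Step 3: The second assertion.} Now $z=\nabla^\perp\Theta\in V_0$ and $N_P^0=-\lag u,z\rag$. By~\eqref{eq},
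$$
\dot N_P^0=\int_D\Omega\,\Delta\Theta\dd x+\gamma\lag u,z\rag-b(u,z,u).
$$
The last term is a continuous affine function of $u\in H$ plus the remainder $b(u-u_*,z,u-u_*)$, which is $O(\|u-u_*\|_{L^\infty}\|u-u_*\|)=O(|t-t_0|^{3/4-})$. For the first term, note that $\Delta\Theta\in H^{1-}$ is $\frac14$-H\"older in $y$ with values in $L^2(\Gamma)$. Lemma~\ref{L:layer} then gives
$$
\int_D\Omega^\delta\Delta\Theta\dd x=\int_\Gamma U_{\ell^\delta}\,\Delta\Theta\dd s+O(\delta^{5/4-}).
$$
So $N_P^0$ satisfies~\eqref{good}.
\end{proof}

\subsection{The streaming term}

\begin{lemma}\label{L:stream}
Let $k=2$, or let $k=3$ and $\omega=0$ on $(0,T)\times\Gamma$. Put $\varpi_k=\p_y^k\psi(t_0)|_\Gamma$ and $U=U_e$. Then
$$
\delta^{-k-1}\mathcal L[g,a]\to\hat a\int_\Gamma\varpi_k\,(p_kUg'+q_kU'g)\dd s,
$$
where
$$
p_2=\frac{-1+3i}2,\quad q_2=\frac{-3+5i}2,\qquad p_3=\frac32\kappa_0^3,\quad q_3=\Bigl(4+\frac{3i}2\Bigr)\kappa_0^3.
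$$
\end{lemma}
\begin{proof}
{\it Step 1: Reduction to the leading order.} In both cases $\p_y^j\psi=0$ on $\Gamma$ for $j<k$. By Lemma~\ref{L:adj}, interpolation, and elliptic regularity, $\psi$ is H\"older continuous in time with values in
$$
H^{k+7/4}(\OO)\subset\mathcal Y:=C^{k+1/4}([0,y_0],H^1(\Gamma)).
$$
Write $|\cdot|_\Gamma$ for the $L^2$ norm in $s$ at a fixed $y$. Then $|\p_s\psi|_\Gamma+y|\p_y\psi|_\Gamma\lesssim y^k\|\psi\|_{\mathcal Y}$, and hence
$$
|\{E,\psi\}|_\Gamma+\delta^2|\{\Delta E,\psi\}|_\Gamma\lesssim\delta^ke^{-cy/\delta}\|\psi\|_{\mathcal Y}.
$$
Also $|\vartheta(y)|_\Gamma\le y\int_0^y|\p_y^2\vartheta|_\Gamma\dd y'$. Consequently, up to a factor that decays rapidly in $\tau$, the integral over $x$ in $\mathcal L$ is bounded by
\begin{equation}\label{size}
C\delta^k\|\psi\|_{\mathcal Y}\int_0^{y_0}e^{-cy/\delta}\bigl(|\Omega|_\Gamma+|\p_y^2\vartheta|_\Gamma\bigr)\dd y.
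\end{equation}
This estimate is bilinear, and we use it three times.

First, $\nabla u\in H^{1/2-}$ belongs to $L^p(0,y_0;L^2(\Gamma))$ for all $p<\infty$. So the integral in~\eqref{size} is $O(\delta^{1-})$. By the H\"older continuity in time, we can replace $\psi(t)$ by $\psi(t_0)$ with an error $o(\delta^{k+1})$.

Second, the only remaining time dependence, besides that of $\varrho\vartheta$ and $\varrho\Omega$, is in $E$, and $E(\cdot,x)\in\TT$. We may thus write $\vartheta^\delta$ and $\Omega^\delta$ in their place. By Lemma~\ref{L:layer} and~\eqref{size}, replacing both $\Omega^\delta$ and $\p_y^2\vartheta^\delta$ by $\Omega_0$ costs $O(\delta^{k+3/2-})$.

Third, we replace $\psi(t_0)$ by $\varpi_ky^k/k!$, the factors $\chi$ and $\mathfrak j$ by $1$, and $\Delta E$ by $\p_y^2E$. Each of these changes gains at least $\delta^{1/4}$ on the bound $\delta^{k+1-}$.

\smallskip
{\it Step 2: Computation.} Put $Y=y/\delta$ and $f(Y)=Y-\kappa_0^{-1}(1-e^{-\kappa_0Y})$. By~\eqref{ell} and~\eqref{kappa}, the expressions that now stand for $\delta^{-2}\vartheta^\delta$ and $\Omega^\delta$ converge to $Uf(Y)e^{i\tau}$ and $Uf''(Y)e^{i\tau}$. Moreover, $\int e^{i\tau}E\dd\tau$ has become $\delta\hat a\,\kappa_0\,g\,e^{-Y/\kappa_0}$. By dominated convergence, $\delta^{-k-1}\mathcal L$ tends to
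$$
\hat a\int_\Gamma\int_0^\infty U\,(f''+if)\,e^{-Y/\kappa_0}\Bigl(g\varpi_k'\frac{Y^k}{k!}+\kappa_0\,g'\varpi_k\frac{Y^{k-1}}{(k-1)!}\Bigr)\dd Y\dd s.
$$
Since $f''+if=2\kappa_0e^{-\kappa_0Y}+iY-\kappa_0$ and $\kappa_0+\kappa_0^{-1}=\sqrt2$, we have
$$
c_j:=\int_0^\infty(f''+if)\,e^{-Y/\kappa_0}\frac{Y^j}{j!}\dd Y=2^{(1-j)/2}\kappa_0-(j+1+i)\kappa_0^j.
$$
An integration by parts in $s$ gives $p_k=\kappa_0c_{k-1}-c_k$ and $q_k=-c_k$. It remains to insert
$$
\kappa_0c_1=1-i,\quad c_2=\tfrac12(3-5i),\quad\kappa_0c_2=-\tfrac12(5+3i)\kappa_0^3,\quad c_3=-\bigl(4+\tfrac{3i}2\bigr)\kappa_0^3.
$$
\end{proof}

\subsection{The slip velocities}

The geometric assumption is used only in the following lemma.

\begin{lemma}\label{L:geom}
Let $\mathfrak A\subset C^\infty(\Gamma)$ be a real unital algebra that contains $U_e'$ and is invariant under $U_e\p_s$ for all $e\in\LL$. Then there is a dense open set $O\subset\Gamma$ such that $\mathfrak A$ separates each point of $O$ from every other point of $\Gamma$. Moreover, the points where $U_eU_e'\ne0$ for some $e\in\LL$ are dense in $\Gamma$.
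\end{lemma}
\begin{proof}
Let $\Phi(\zeta)=R\zeta+O(1)$, $R>0$, map $\{|\zeta|>1\}$ conformally onto $D$. Write the point $s\in\Gamma$ as $\Phi(e^{i\theta(s)})$; then $\theta'=1/|\Phi'|>0$. The potential of $W_e$ on $\Gamma$ is $-2R\,e\cdot(\cos\theta,\sin\theta)$. Therefore $U_e=\mathbf U\cdot e$, where
$$
\mathbf U=2R\theta'\,(\sin\theta,-\cos\theta),\qquad\det(\mathbf U,\mathbf U')=\frac{|\mathbf U|^3}{2R}>0.
$$

{\it Case {\rm(a)}.} At each point, $U_eU_e'\neq0$ for some $e$. Let $O=\{\mathbf U''\ne0\}$. If $\mathbf U$ were affine on an arc, the determinant would be constant there, and so would $|\mathbf U|$. This would force $\mathbf U'=0$, which is impossible. Thus $O$ is dense.

The algebra contains the entries of $\mathbf U'$ and $\mathbf U\otimes\mathbf U''$. If it does not separate $s_1\in O$ from $s_2$, then $\mathbf U'(s_2)=\mathbf U'(s_1)$ and $\mathbf U(s_2)=c\,\mathbf U(s_1)$ for some $c$. The sign of the determinant gives $c>0$. So $\theta(s_2)=\theta(s_1)$ modulo $2\pi$, and $s_2=s_1$.

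\smallskip
{\it Case {\rm(b)}.} We may assume that $\LL$ is spanned by $e=(1,0)$. The function $U=2R\theta'\sin\theta$ is analytic and non-constant, so $UU'$ has finitely many zeros. The two zeros of $U$ are simple and cut $\Gamma$ into two open arcs. Let $O$ be the union of these arcs.

Suppose that $s_1\in O$ is not separated from $s_2$, and let $s_j(t)$, $t\in\R$, be the integral curves of $U\p_s$ through these points. All derivatives of the analytic functions $U'(s_j(t))$ agree at $t=0$, so these functions coincide. The limits of $U'(s_1(t))$ as $t\to\pm\infty$ have opposite signs, hence $s_2\in O$. Since $\frac{\mathrm d}{\mathrm dt}\log|U(s_j(t))|=U'(s_j(t))$, we have $\dot s_2=c\,\dot s_1$ for a constant $c$. For each curve, $\int_\R\dot s_j^2\dd t$ is the integral of $|U|$ over an arc, which equals $4R$. Thus $c=\pm1$.

If $c=1$, the curves lie on the same arc and $s_1(t)-s_2(t)$ is constant. Letting $t\to\infty$, we get $s_1=s_2$.

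If $c=-1$, the curves lie on different arcs. The potential $-2R\cos\theta$ starts from $-2R$ and grows at the same rate $U^2$ along both. Hence $\theta(s_2(t))=-\theta(s_1(t))$, and the equality of the speeds shows that $|\Phi'(e^{i\theta})|$ is even in $\theta$. The function $\log\Phi'$ is holomorphic outside the unit disc and real at infinity, so $\Phi'(\bar\zeta)=\overline{\Phi'(\zeta)}$. Then $\Sigma$ has a horizontal axis of symmetry, contrary to the assumption.
\end{proof}

\subsection{Proof of Theorem~\ref{T:dense}}

{\it Step 1: The streaming identity.} We evaluate the terms of~\eqref{main} at order $\delta^3$. For $P=P_g$ we have $\Theta=\{H_g,\psi(t_0)\}=-yg'\varpi_2+O(y^{5/4})$ in $L^2(\Gamma)$. The $H^{-1}$ bound in Lemma~\ref{L:layer} gives
$$
(N_{P_g}^0)^\delta=-\delta\,\kappa^{-1}\int_\Gamma\varpi_2\,U_{\ell^\delta}\,g'\dd s+O(\delta^{9/4-}).
$$
With Lemma~\ref{L:outer}, \eqref{ell}, and \eqref{kappa}, this implies
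$$
\delta^{-2}\pair{N_{P_g},\kappa^{-1}a}\to-\hat a\int_\Gamma\varpi_2\,U_e\,g'\dd s.
$$
By Lemma~\ref{L:stream} and \eqref{R}, it follows that $\pair{Z_g,a}=-\delta\pair{Z_{\Lambda g},\kappa^{-1}a}+O(\delta^3)$ for all $g$ and $a$. Starting from the trivial bound $O(1)$ and using this relation three times, we get $\pair{Z_g,a}=O(\delta^3)$ for all $g$ and $a$. The term with $Z_{\Lambda g}$ in~\eqref{main} is thus $O(\delta^4)$. Since $\varpi_2=\omega(t_0)|_\Gamma$, we conclude that
\begin{equation}\label{stream}
\delta^{-3}\pair{Z_g,a}\to\frac{\hat a}2\int_\Gamma\omega(t_0)\bigl((3-3i)\,U_e\,g'+(3-5i)\,U_e'\,g\bigr)\dd s.
\end{equation}
From now on we take $\hat a=1$.

\smallskip
{\it Step 2: Vanishing of $\omega$ on $\Gamma$.} Let $\GG$ be the space of real $g\in C^\infty(\Gamma)$ such that $Z_g\equiv0$ on $(0,T)$. Recall that $Z_g$ is continuous, and that the rational $t_0$ and the vector $e$ are arbitrary.

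Since $W_e$ is tangent to $\Gamma$ and $\nabla\psi=0$ on $\Gamma$, the gradient of $W_e\cdot\nabla\psi$ vanishes on $\Gamma$. By \eqref{base} and Lemma~\ref{L:outer}, $Z_{U_e}$ is of imaginary type. The real part of~\eqref{stream} with $g=U_e$ then gives
$$
U_eU_e'\in\GG,\qquad e\in\LL.
$$
If $g\in\GG$, the real and imaginary parts of~\eqref{stream} both vanish. Hence
$$
U_e\,g'\in\GG,\qquad U_e'\,g\in\GG.
$$
The algebra $\mathfrak A=\{f\in C^\infty(\Gamma):f\GG\subset\GG\}$ therefore contains $U_e'$. It is invariant under $U_e\p_s$, because $(U_ef')g=U_e(fg)'-fU_eg'$. By Lemma~\ref{L:geom} and the Stone--Weierstrass theorem, its uniform closure contains all continuous functions supported in $O$. The measure $\omega(t)U_eU_e'\dd s$ annihilates $\mathfrak A$, so it vanishes on $O$. By density and continuity,
$$
\omega=0\quad\text{on }(0,T)\times\Gamma.
$$

\smallskip
{\it Step 3: Vanishing of the normal derivative.} Now all the $Z_g$ vanish, and $\nabla\varphi=0$ on $\Gamma$. By Lemma~\ref{L:outer}, $N_{P_g}$ is of imaginary type. So $\delta^{-3}\pair{N_{P_g},\kappa^{-1}a}\to ic\kappa_0=c\kappa_0^3$ for some real $c$. Divide \eqref{main} by $\kappa_0^3\delta^4$, and use \eqref{R} and Lemma~\ref{L:stream} with $k=3$. In the limit,
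$$
c+\int_\Gamma\varpi_3\Bigl(\frac32U_e\,g'+\Bigl(4+\frac{3i}2\Bigr)U_e'\,g\Bigr)\dd s=0.
$$
The imaginary part gives $\int_\Gamma\varpi_3U_e'g\dd s=0$ for every real $g$. Here $\varpi_3=\p_y\omega(t_0)|_\Gamma$. Fix $e\ne0$ and an open arc $\Gamma_0$ on which $U_e'\ne0$. Then $\p_y\omega=0$ on $(0,T)\times\Gamma_0$.

\smallskip
{\it Step 4: Unique continuation.} We use the following theorem~\cite{FL,F}. Let $G\subset\R^2$ be a disc, $I$ a compact interval, $\mathbf a\in L^\infty(I\times G)$ a vector field, and $\mathbf c\in C(I,L^r(G))$, $r>2$, a matrix field. Let $v\in L^2(I,H^1(G))$ and $p\in L^2(I\times G)$ satisfy
$$
\p_tv-\Delta v+\mathbf a\cdot\nabla v+\mathbf cv+\nabla p=0,\qquad\diver v=0.
$$
If $v$ vanishes on $I\times G_0$ for a non-empty open set $G_0\subset G$, then $v\equiv0$.

Take a small disc $G$ centred on $\Gamma_0$ with $G\cap\Gamma\subset\Gamma_0$. By Steps 2 and~3, the functions $\varphi$ and $\omega$, which are zero in $\Sigma$, belong to $C(H^2(G))$. So \eqref{adjvort} holds in the whole of $G$, and hence \eqref{adjpde} holds there with some pressure. The field $w$ vanishes in $\Sigma$, and by~\eqref{ureg} it is continuous in time with values in $W^{1,3}(G)$. After reversing time, the quoted theorem gives $\varphi=0$ in $(0,T)\times G$. Repeating the argument along chains of discs in the connected set $D$, we get $\varphi=0$ on $(0,T)\times D$. By continuity, $\varphi_T=0$. \qed

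\section{Appendix}

We use the following form of H\"older maximal regularity; see \cite[Section~4.3]{Lun}. Let $\mathsf A$ be a positive self-adjoint operator in a Hilbert space $X$, and let $x$ be a mild solution of $\dot x+\mathsf Ax=f$ with $f\in C^a(X)$, $0<a<1$. Then
\begin{equation}\label{MR}
x\in C^{1+a}(X)\cap C^a(D(\mathsf A)),\qquad\dot x\in C(D(\mathsf A^{a-})).
\end{equation}

\subsection{Proof of Proposition~\ref{P:reg}}

By the Cameron--Martin theorem, we may assume that $\beta$ is centred. By~\eqref{frac}, $K_e\in D(A^{1/4-})$. At a point $\varsigma$ of the spectrum of $A$, an increment of $Y$ over a time $h$ has variance $\lesssim\min\{h,\varsigma^{-1}\}$, and an increment of $Y-K_\beta$ has variance $\lesssim\min\{h,\varsigma h^2\}$. Integrating against the spectral measures of the $K_e$ and using Kolmogorov's criterion, we find that, on $[0,T]$,
\begin{equation}\label{Y}
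Y\in C^a(D(A^\theta))\ \text{ for }a<\tfrac12,\ a+\theta<\tfrac34,\qquad Y-K_\beta\in C^{3/4-}(H).
\end{equation}
A shift $\zeta\in\mathcal E_T$ adds to $Y$ an element of $C([0,T],V)$. The function $r=u-Y$ has to solve $\dot r+Ar+B(r+Y,r+Y)=0$. For $Y\in C([0,T],V)$, existence and uniqueness in $\XX_T$ follow from~\eqref{b} by the Galerkin method, as for the two-dimensional Navier--Stokes system; cf.~\cite{KS,TT}.

We have $\|B(u,u)\|\lesssim\|u\|_{L^\infty}\|u\|_1$ and $\|r\|_{L^\infty}^2\lesssim\|r\|\|Ar\|$. Testing the equation with $Ar$, we get
$$
\tfrac{\mathrm d}{\mathrm dt}\|r\|_1^2+\|Ar\|^2\lesssim\bigl(\|r\|^2\|u\|_1^2+\|Y\|_{L^\infty}^2\bigr)\bigl(\|r\|_1^2+\|Y\|_1^2\bigr).
$$
So $r\in L^\infty(V)\cap L^2(D(A))$ away from $t=0$, and there $B(u,u)\in L^4(H)$. The Duhamel formula now gives $r\in C^a(D(A^\theta))$ for $a+\theta<3/4$. Together with~\eqref{Y}, this proves~\eqref{ureg}.

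To prove~\eqref{wreg}, we use the vorticity equation $\p_t\Omega-\Delta\Omega+\gamma\Omega+\diver(\Omega w)=0$. It may be tested against $\mathsf dv\in H^2_0$ for any $v\in H^2\cap H^1_0$. Hence $\mathsf d\Omega$ is a mild solution of the Dirichlet problem for
$$
(\p_t-\Delta+\gamma)(\mathsf d\Omega)=-\diver(2\Omega\nabla\mathsf d+\mathsf d\Omega w)+\Omega\,(\Delta\mathsf d+w\cdot\nabla\mathsf d).
$$
The right-hand side belongs to $C^{1/4-}(H^{-1})$. By~\eqref{MR} with $X=H^{-1}$,
$$
\mathsf d\Omega\in C(H^1_0)\cap C^1(H^{-1})\subset C^{1/2}(L^2).
$$
The field $\mathsf du\in H^1_0$ has curl $\mathsf d\Omega+\nabla^\perp\mathsf d\cdot u$ and divergence $\nabla\mathsf d\cdot u$. Both lie in $C^{1/2-}(L^2)\cap C(H^1)$. Thus $\mathsf du\in C^{1/2-}(H^1)\cap C(H^2)$, which implies~\eqref{wreg}. \qed

\subsection{Proof of Lemma~\ref{L:adj}}

By \eqref{Bstar} and \eqref{ureg}, $\|B^*(u)\varphi\|\lesssim\|\varphi\|_1$ locally in time. Parabolic smoothing gives first $\varphi\in C(V)$ and then $\varphi\in C^{1/2-}(V)\cap C(H^{2-})$. In particular, $\nabla\varphi\in C(L^q)$ for $2\le q<\infty$. For any $a<1/2$, we have $u\in C^a(L^p)$ if $p>2$ is close enough to $2$. So \eqref{Bstar} shows that $B^*(u)\varphi\in C^{1/2-}(H)$. By~\eqref{MR},
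$$
\varphi\in C^{3/2-}(H)\cap C^{1/2-}(D(A)),\qquad\dot\varphi\in C(H^{1-}),
$$
and $\varphi\in C^{1-}(V)$ by interpolation. Modulo a gradient, the term $\sum\varphi_j\nabla w_j$ in~\eqref{adjpde} equals $-\sum w_j\nabla\varphi_j$. Hence $\varphi(t)$ solves a Dirichlet Stokes problem with right-hand side in $C(H^{1-})$, and $\varphi\in C(H^{3-})$.

Now let $\omega=0$ on $\Gamma$. Then $\nabla\varphi\in C(H^{2-}\cap H^1_0)$. The inequalities of Sobolev and Hardy give $|\nabla\varphi|\lesssim\mathsf d^{1-}$ and $\nabla\varphi/\mathsf d\in C(H^{1-})$. Let $f$ be the right-hand side of~\eqref{adjvort}. We have $Q(\nabla w,\nabla\varphi)=Q(\mathsf d\nabla u,\nabla\varphi/\mathsf d)$, and $H^1\cdot H^{1-}\subset H^{1-}$ in two dimensions. So \eqref{wreg} implies that $f\in C(H^{1-})$.

Denote by $[\cdot]$ an increment over a time $h$. Then $\|[f]\|_{L^2}$ is bounded by a constant times
$$
\|[u]\|_{L^p}\|\nabla\omega\|_{L^q}+|[\ell]|\,\|\nabla\omega\|_{L^2}+\|w\|_{L^\infty}\|[\varphi]\|_{H^2}+\|\nabla u\|_{L^3}\|\nabla[\varphi]\|_{L^6}+\|\mathsf d^{1-}\nabla[u]\|_{L^2},
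$$
where $1/p+1/q=1/2$ and $p$ is close to $2$. Each term is $O(h^{1/2-})$; for the last one we use~\eqref{wreg} and H\"older's inequality. Thus $f\in C^{1/2-}(L^2)$. Applying \eqref{MR} to $\gamma-\Delta$ with the Dirichlet condition, we get $\omega\in C^{3/2-}(L^2)$ and $\p_t\omega\in C(H^{1-})$. Elliptic regularity in~\eqref{adjvort} then gives $\omega\in C(H^{3-})$. \qed

\end{document}
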